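# Spin decomposition matrices of the symmetric groups are triangular

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd prime $p$ we prove that the $p$-modular decomposition matrix of the spin supermodules of the symmetric group is triangular, with explicit powers of $2$ on the diagonal. This was known for $p=3$ and $p=5$. The rows of the triangular part are indexed by the Schur regular partitions of Tsuchioka and Watanabe, and the resulting labels of the irreducibles agree with their crystal labels. This answers their question. We also compute the diagonal blocks of the matrix and prove a new spin analogue of James's regularisation theorem.

## 1. Introduction

Throughout, $p=2h+1$ is an odd prime and $I=\{0,\dots,h\}$. Spin representations of $\mathfrak S_n$ are modules over the twisted group superalgebra $\mathcal T_n$. As usual we work with supermodules, which amounts to grouping associate representations together. In characteristic $0$ the irreducible supermodules $S(\lambda)$ are indexed by the strict partitions of $n$.

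### 1.1. The problem and earlier results

The rows of the decomposition matrix of $\mathfrak S_n$ indexed by $p$-regular partitions form a unitriangular matrix [FMP, Ja]. The corresponding spin problem goes back to [BMO, ABO]: find a set of strict partitions whose rows form a square triangular matrix with powers of $2$ on the diagonal. The following was known.

- Bessenrodt, Morris and Olsson [BMO] solved the problem for $p=3$. Andrews, Bessenrodt and Olsson obtained a weaker result of the same kind for $p=5$; see [ABO] and [Be, Theorem 3.10]. These methods fail for $p\ge7$ (see [BG, LT]).
- Brundan and Kleshchev [BK2] found one distinguished composition factor of each $S(\lambda)$. In general, not every irreducible arises in this way.
- Brunat and Gramain [BG] constructed basic sets for all $p$, without triangularity.
- Special families were understood: blocks of weight one [Mü], two-row partitions [Mo], and RoCK blocks of abelian defect [FKM].

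Tsuchioka and Watanabe [TW] defined a candidate set $\mathsf{Schur}_p$ for every $p$ and proved that it carries the right crystal structure. They asked whether it makes the decomposition matrix triangular [TW, §1.3, §1.5]. We prove that it does.

### 1.2. Results

A partition is *$p$-strict* if only multiples of $p$ are repeated. Following [TW], let $\mathcal S_p$ be the set of $p$-strict partitions $\mu$ such that, for all $r$ and $k$,

- (S2) $\mu_r-\mu_{r+h}\ge p$;
- (S3) $(\mu_r,\mu_{r+d})\ne(kp+d,\,kp-d)$ for $1\le d\le h$;
- (S4) $(\mu_r,\mu_{r+d})\ne(kp+h+d,\,kp+h+1-d)$ for $1\le d\le h$;
- (S5) $(\mu_r,\mu_{r+h+d})\ne(kp+p+d,\,kp-d)$ for $0\le d\le h$.

These conditions refer to nonzero parts only.

By [TW, Theorem 1.11] and [BK1], both $\mathcal S_p$ and the set of irreducible spin supermodules in characteristic $p$ are copies of the crystal $B(\Lambda_0)$ of type $A^{(2)}_{p-1}$. Let $D^\mu$ be the irreducible corresponding to $\mu\in\mathcal S_p$, and put
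$$d_{\lambda\mu}=[S(\lambda):D^\mu].$$
The set $\mathsf{Schur}_p$ is the image of an explicit injection $\mu\mapsto\hat\mu$ from $\mathcal S_p$ to the strict partitions [TW, §5], recalled in §2.3. In [TW], $\hat\mu$ is the $\mathsf{Schur}_p$-label of $D^\mu$.

We use unshifted Young diagrams, with nodes $(r,c)$ and column lengths $\lambda'_c$. Column $c$ and its nodes have *residue* $i\in I$ if $c\equiv i+1$ or $c\equiv-i\pmod p$. For $i\in I$ put
$$N_{ij}(\lambda)=\#\{i\text{-nodes of }\lambda\text{ in columns}\ge jp-h\}\qquad(j\ge0),$$
$$a_{ij}(\lambda)=\#\{r:|\lambda_r-jp|\le i\}-i\qquad(j\ge1).$$
For partitions of the same size, write $\lambda\lesssim\nu$ if $N_{ij}(\lambda)\le N_{ij}(\nu)$ for all $i,j$. Write $\lambda\sim\nu$ if all these are equalities. Thus $\lambda\sim\nu$ means that the two partitions have the same

- lengths of the columns $1,\dots,h$ and of all columns of residue $h$, and
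- sums $\lambda'_{jp-i}+\lambda'_{jp+i+1}$, for $i\in I$ and $j\ge1$.

Within a $\sim$-class, the numbers $a_{ij}$ therefore have fixed parities and determine the partition.

Define $\lambda\preceq\nu$ to mean that $\lambda\lesssim\nu$ and, in case $\lambda\sim\nu$, that
$$|a_{ij}(\lambda)-\tfrac12|\le|a_{ij}(\nu)-\tfrac12|\quad\text{for all }i,j.$$
This is a partial order, because an integer $a$ is determined by its parity and by $|a-\frac12|$.

Finally, let $\ell(\lambda)$ be the number of parts of $\lambda$ and $\ell_p(\lambda)$ the number of parts divisible by $p$. Put
$$\delta(\lambda)=\begin{cases}2^{\lfloor \ell_p(\lambda)/2\rfloor}&\text{if }|\lambda|-\ell(\lambda)\text{ is even},\\ 2^{\lceil \ell_p(\lambda)/2\rceil}&\text{if }|\lambda|-\ell(\lambda)\text{ is odd}.\end{cases}$$

**Theorem A (triangularity).** *Let $\mu\in\mathcal S_p$, and let $\lambda$ be a strict partition of the same size. Then $d_{\lambda\mu}=0$ unless $\lambda\preceq\hat\mu$. Moreover, $d_{\hat\mu\mu}=\delta(\mu)$.*

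We also determine every $d_{\lambda\mu}$ with $\lambda\sim\mu$. Fix $\mu\in\mathcal S_p$. The *boxes* of *window* $j\ge1$ are the pairs $(i,s)$ with $i\in I$ and $1\le s\le|a_{ij}(\mu)|$. A *ribbon* is a maximal run of boxes $(i_1,s),(i_1+1,s),\dots,(i_2,s)$ in one window. It is *inner* if $i_1=0$, *outer* if $i_2=h$, and *free* otherwise. We shall see that no ribbon is both inner and outer. Let $f(\mu)$ be the total number of free ribbons.

A *colouring* gives each box a sign $\epsilon_j(i,s)=\pm1$. The sign must be constant on each ribbon, equal to $(-1)^{s-1}$ on inner ribbons, and equal to $-1$ on outer ribbons. Let $Q(\mu)$ be the set of strict partitions $\lambda\sim\mu$ such that, for some colouring,
$$a_{ij}(\lambda)=\sum_s\epsilon_j(i,s)\quad\text{for all }i,j.\tag{1.1}$$

**Theorem B (diagonal blocks).** *Let $\mu\in\mathcal S_p$. Then $|Q(\mu)|=2^{f(\mu)}$. For strict $\lambda\sim\mu$, we have $d_{\lambda\mu}=\delta(\mu)$ if $\lambda\in Q(\mu)$, and $d_{\lambda\mu}=0$ otherwise.*

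**Example.** For $p=7$ and $n=21$ one diagonal block is the following. Here $\widehat{(7,7,7)}=(9,7,5)$, and the other two labels are fixed by $\mu\mapsto\hat\mu$.

| | $D^{(10,7,4)}$ | $D^{(8,7,6)}$ | $D^{(7,7,7)}$ |
|---|---|---|---|
| $S(10,7,4)$ | 1 | 0 | 0 |
| $S(8,7,6)$ | 0 | 1 | 0 |
| $S(9,7,5)$ | 1 | 1 | 2 |

So Theorem A would be false with the lexicographic order, the dominance order, or their reverses in place of $\preceq$.

Our proofs use a new family of ladders. Put $\bar c=c-\lceil c/p\rceil$, and define the *level* of a node by
$$L(r,c)=\bar c+2(r-1).$$
A *ladder* consists of all nodes with a given residue and level. Let $x_{it}(\lambda)$ be the number of $i$-nodes of $\lambda$ of level $t$, and let $x(\lambda)=(x_{it}(\lambda))$. The ladders of [BK2] use $\bar c+(p-1)(r-1)$ instead, and coincide with ours only for $p=3$.

**Theorem C (regularisation).** *For each strict partition $\lambda$ there is a unique $\lambda^R\in\mathcal S_p$ with $x(\lambda^R)=x(\lambda)$. We have $d_{\lambda\lambda^R}=\delta(\lambda)$. If $d_{\lambda\mu}\neq0$, then*
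$$\sum_{s\ge t}x_{is}(\lambda^R)\le\sum_{s\ge t}x_{is}(\mu)\quad\text{for all }i,t.$$

**Corollary D.**

1. *$D^\mu$ is a composition factor of some $S(\lambda)$ with at most $k$ rows if and only if $\ell(\mu)\le k$.*
2. *Let $n\ge2$, and fix a residue content with $\gamma$ nodes of residue $0$. Let $G$ be the double cover of $\mathfrak S_n$ if $n-\gamma$ is even, and of $\mathfrak A_n$ if $n-\gamma$ is odd. The usual, ungraded, spin decomposition matrix of $G$ for this content has a set of rows forming a square triangular matrix with diagonal entries $2^{\lfloor\ell_p(\mu)/2\rfloor}$.*

For two rows, Corollary D(1) and the values $\delta(\mu)$ agree with Morotti's results [Mo].

### 1.3. Method

Section 2 shows that $\mathcal S_p$ is a set of representatives for the ladder contents $x(\lambda)$. Section 3 shows that reading $\mu$ ladder by ladder gives an extremal weight of $D^\mu$. Section 4 analyses the shifted tableaux of that weight, and Section 5 deduces the theorems.

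The use of ladders and extremal weights follows [Ja, BMO, BK2]. In type $A^{(1)}$, ladders of nonstandard slope were studied by Fayers [Fa], and Tingley [Ti] related partition crystals to monomial crystals. Those papers suggested our choice of ladders.

## 2. Ladders and strands

### 2.1. Strands

For $i\in I$ we have $\overline{jp-i}=2hj-i$ and $\overline{jp+i+1}=2hj+i$. In particular, the level of a node has the same parity as its residue.

Let $\lambda$ be $p$-strict. The *height* of column $c$ is $y(c)=\bar c+2\lambda'_c$. The nodes of this column have levels $\bar c,\bar c+2,\dots,y(c)-2$. Hence $x(\lambda)$ carries the same information as the multisets of heights of the $i$-columns, for $i\in I$. If $m_c$ is the multiplicity of $c$ as a part, then
$$y(c+1)-y(c)=\begin{cases}1-2m_c&\text{if }p\nmid c,\\-2m_c&\text{if }p\mid c.\end{cases}\tag{2.1}$$

A *path* is a function $z:I\to\mathbb Z$ with $z(i)\equiv i\pmod 2$ whose *steps* $z(i)-z(i-1)$ are all $\pm1$. The *strands* of $\lambda$ are the paths
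$$w_{2j}(i)=y(jp-i)\quad(j\ge1),\qquad w_{2j+1}(i)=y(jp+i+1)\quad(j\ge0).$$
For $j\ge1$ they satisfy
$$w_{2j-1}(h)=w_{2j}(h),\qquad w_{2j}(0)\ge w_{2j+1}(0).\tag{2.2}$$
Conversely, by (2.1), a sequence of paths that satisfies (2.2) and eventually agrees with the strands of $\varnothing$ comes from a unique $p$-strict partition. Note that
$$2a_{ij}(\lambda)=w_{2j}(i)-w_{2j+1}(i).$$

For each $i$, let $z_1(i)\le z_2(i)\le\cdots$ be the increasing rearrangement of $w_1(i),w_2(i),\dots$. Changing each term of a sequence by at most $1$ changes its $k$th smallest term by at most $1$. So each $z_k$ is again a path. We call the $z_k$ the *sorted strands*. They satisfy $z_{2j-1}(h)=z_{2j}(h)$ and eventually agree with the strands of $\varnothing$. The sorted strands and $x(\lambda)$ determine each other.

### 2.2. Regularisation

**Lemma 2.1.** *A $p$-strict partition $\mu$ lies in $\mathcal S_p$ if and only if*

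- *(a) $w_k\le w_{k'}$ pointwise whenever $\lfloor k/2\rfloor<\lfloor k'/2\rfloor$, and*
- *(b) $(a_{i-1,j}(\mu),a_{ij}(\mu))\neq(0,1)$ for all $1\le i\le h$ and $j\ge1$.*

*Proof.* Condition (b) restates (S3). Comparing consecutive values of $\lfloor k/2\rfloor$, condition (a) says that $\mu$ has

- at most $h$ parts in each interval $[c,c+p-1]$;
- at most $h-i$ parts in $[jp+i+1,\,jp+p-i-1]$, for $j\ge0$ and $i\in I$;
- at most $h+i$ parts in $[jp-i,\,jp+p+i]$, for $j\ge1$ and $i\in I$.

The first bound is (S2). The other two imply (S4) and (S5), and they hold in $\mathcal S_p$ by [TW, Proposition 2.8]. ∎

For $\mu\in\mathcal S_p$ and a fixed window $j\ge1$, we use the notation
$$V=z_{2j},\qquad U=z_{2j+1},\qquad g_i=\tfrac12\big(U(i)-V(i)\big),\qquad \underline g_i=\min(g_0,\dots,g_i).$$
By (a), $g_i=|a_{ij}(\mu)|$. The sequence $a_{0j},\dots,a_{hj}$ starts at $m_{jp}\ge0$, ends at a value $\le0$, and changes by at most $1$ at each step. So it has a first zero $i_0$, and by (b) it is nonpositive afterwards. Therefore
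$$(w_{2j}(i),w_{2j+1}(i))=\begin{cases}(U(i),V(i))&\text{if }i\le i_0,\\ (V(i),U(i))&\text{if }i\ge i_0.\end{cases}\tag{2.3}$$
Also $w_1=z_1$. Since $g_{i_0}=0$, no ribbon is both inner and outer.

**Proposition 2.2.** *For each $p$-strict $\lambda$ there is a unique $\lambda^R\in\mathcal S_p$ with $x(\lambda^R)=x(\lambda)$.*

*Proof.* Uniqueness follows from (2.3), since $i_0$ is the first point at which $z_{2j}$ and $z_{2j+1}$ meet.

For existence, we first show that the sorted strands $z_{2j}$ and $z_{2j+1}$ of $\lambda$ meet. Suppose they do not. Then each set $K_i=\{k:w_k(i)\le z_{2j}(i)\}$ has exactly $2j$ elements.

If $K_i\ne K_{i+1}$, choose $k\in K_i\setminus K_{i+1}$ and $k'\in K_{i+1}\setminus K_i$. Then $w_{k'}-w_k$ is at least $2$ at $i$ and at most $-2$ at $i+1$, which is impossible. Hence $K_0=K_h$. Now (2.2) shows that $k\in K_0$ implies $k+1\in K_0$. This contradicts the finiteness of $K_0$.

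We may therefore define new strands from the $z_k$ by $w_1=z_1$ and (2.3). They satisfy (2.2), (a) and (b), and they eventually agree with the strands of $\varnothing$. They define $\lambda^R$. ∎

### 2.3. The constructions of Tsuchioka and Watanabe

Let $\mu\in\mathcal S_p$. In window $j\ge1$, [TW, Definition 2.10] defines sets $\mu^+\subseteq[jp+1,jp+h]$ and $\mu^-\subseteq[jp-h,jp-1]$ by
$$jp\pm i\in\mu^\pm\iff\begin{cases}jp\mp i\text{ is not a part of }\mu&\text{if }i\le i_0,\\ jp\pm i\text{ is a part of }\mu&\text{if }i>i_0.\end{cases}$$
For $j=0$, $\mu^+$ is the set of parts that are at most $h$. By (2.1) and (2.3), these sets record the steps of the sorted strands:
$$\begin{aligned}jp+i\in\mu^+&\iff\text{the $i$th step of }z_{2j+1}\text{ is }-1,\\ jp-i\in\mu^-&\iff\text{the $i$th step of }z_{2j}\text{ is }+1.\end{aligned}\tag{2.4}$$

The partition $\hat\mu$ is defined window by window in [TW, §5.3]. By (2.4), the numbers $b_i$ used there equal $g_0-g_i$, and the condition $i\in(\gamma_k,\gamma_{k+1}]$ used there means $\underline g_{i-1}=g_0-k$. The definition therefore reads as follows.

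- Parts that are at most $h$ are unchanged.
- The number $jp$ is a part of $\hat\mu$ exactly when $g_0$ is odd.
- The $i$th steps of the strands $(w_{2j},w_{2j+1})$ of $\hat\mu$ are those of $(V,U)$ if $\underline g_{i-1}$ is even, and those of $(U,V)$ if $\underline g_{i-1}$ is odd.

**Lemma 2.3.** *We have $\hat\mu\sim\mu$ and*
$$a_{ij}(\hat\mu)=\tfrac12-(-1)^{\underline g_i}\big(g_i-\underline g_i+\tfrac12\big).\tag{2.5}$$

*Proof.* The formula holds for $i=0$. From $i-1$ to $i$, the left side changes by $-(-1)^{\underline g_{i-1}}(g_i-g_{i-1})$. The right side clearly changes by the same amount if $\underline g_i=\underline g_{i-1}$. Otherwise $g_{i-1}=\underline g_{i-1}$ and $g_i=\underline g_i=g_{i-1}-1$, and both sides change by $(-1)^{\underline g_{i-1}}$. This proves (2.5).

Since $\underline g_h=0$, we get $a_{hj}(\hat\mu)=a_{hj}(\mu)$ for all $j$. So $\mu$ and $\hat\mu$ have the same number of parts in each interval $[jp-h,jp+h]$. Hence their $h$-columns and their columns $1,\dots,h$ agree. The sums $w_{2j}+w_{2j+1}$ for $\mu$ and $\hat\mu$ agree at $h$ and have the same steps, so they agree everywhere. ∎

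## 3. An extremal weight of $D^\mu$

### 3.1. Standard facts

A $\mathcal T_n$-supermodule $M$ in characteristic $p$ is the direct sum of its weight spaces $M_{\mathbf i}$, $\mathbf i\in I^n$. These are the simultaneous generalised eigenspaces of the squared Jucys–Murphy elements. If $\mathbf i$ has $\gamma$ entries equal to $0$, put
$$[M]_{\mathbf i}=2^{-\lceil(n-\gamma)/2\rceil}\dim M_{\mathbf i}.$$
This is additive on exact sequences.

An irreducible $D$ corresponds to an irreducible supermodule for the Sergeev superalgebra, which we regard as a module for the affine Sergeev superalgebra. With our normalisation, $[D]_{\mathbf i}$ is the coefficient of $\mathbf i$ in the formal character of that module. We use the same notation for the formal characters of all irreducible integral modules of affine Sergeev superalgebras.

Let $J=\{(i,t):i\in I,\ t\ge0,\ t\equiv i \bmod 2\}$, ordered first by $t$ and then by $i$. For a finitely supported $x:J\to\mathbb Z_{\ge0}$, let $\mathbf i(x)$ be the concatenation of the words $i^{x_{it}}$ in this order. Put $x!=\prod x_{it}!$.

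We use the following published results.

**(F1)** The reduction of $S(\lambda)$ satisfies
$$\dim S(\lambda)_{\mathbf i}=2^{\lceil(n-\ell(\lambda))/2\rceil}\cdot\#\{\text{standard shifted $\lambda$-tableaux with residue word }\mathbf i\}.$$
See [Na] and [Kl, Chapter 22].

**(F2)** For irreducible $D$, the number $[D]_{\mathbf i(x)}$ is a multiple of $x!$. Indeed, as a module for the corresponding parabolic subalgebra, this weight space has only outer tensor products of Kato modules $L(i^a)$ as composition factors, and $[L(i^a)]_{i^a}=a!$. See [BK1, §4] and [Kl, Part II].

**(F3)** Let $D$ be an irreducible integral module, and let $a$ be maximal such that some weight of $D$ begins with $i^a$. Then $E=(\tilde e_i^*)^aD$ is irreducible, and $[D]_{i^a\mathbf j}=a!\,[E]_{\mathbf j}$ for all $\mathbf j$. See [BK1, §5] and [Kl, Part II].

**(F4)** The map $D\mapsto E\otimes\tilde f_i^{\,a}b_i$ is Kashiwara's strict crystal embedding $B(\infty)\to B(\infty)\otimes B_i$. The inclusion of $B(\Lambda_0)$ in $B(\infty)$ commutes with $\tilde f_i$ wherever $\tilde f_i$ is nonzero on $B(\Lambda_0)$. See [BK1, §8] and [Kl, Part II].

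Apply (F3) repeatedly, taking the residues in the order given by $J$. This attaches to $D$ a family of exponents $\xi(D):J\to\mathbb Z_{\ge0}$. It is the lexicographically greatest $x$ such that $\mathbf i(x)$ is a weight of $D$, and
$$[D]_{\mathbf i(\xi(D))}=\xi(D)!.\tag{3.1}$$

By (F4) and the tensor product rule (see [NZ, §2]), $\xi(\tilde f_iD)$ is obtained from $\xi=\xi(D)$ by adding $1$ to $\xi_{it}$, where $t$ is the least index maximising
$$\sigma_{it}(\xi)=\xi_{it}+\sum_{(k,s)>(i,t)}\langle h_i,\alpha_k\rangle\,\xi_{ks}.\tag{3.2}$$
For $h\ge2$, the Cartan matrix has $\langle h_0,\alpha_1\rangle=\langle h_{h-1},\alpha_h\rangle=-2$, and its other entries between adjacent indices are $-1$. For $h=1$ it has $\langle h_0,\alpha_1\rangle=-4$ and $\langle h_1,\alpha_0\rangle=-1$.

### 3.2. The ladder word is extremal

**Proposition 3.1.** *For $\mu\in\mathcal S_p$ we have $\xi(D^\mu)=x(\mu)$.*

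*Proof.* Suppose $\nu=\tilde f_i\mu$ in $\mathcal S_p$. By [TW, Theorem 1.11], $\nu$ is obtained by adding one $i$-node to $\mu$. By induction on the size, it suffices to show that the level of this node is the least $t$ maximising $\sigma_{it}(x(\mu))$.

Using the sorted strands of $\mu$, define for $k\ge1$
$$(Z_k,Z'_k,Z''_k)=\begin{cases}\big(z_k(0),\,z_k(1),\,z_k(1)\big)&\text{if }i=0,\\ \big(z_k(i),\,z_k(i-1),\,z_k(i+1)\big)&\text{if }0<i<h,\\ \big(z_{2k}(h),\,z_{2k-1}(h-1),\,z_{2k}(h-1)\big)&\text{if }i=h.\end{cases}$$
Put $\kappa_k=\frac12(Z'_k+Z''_k)-Z_k\in\{1,0,-1\}$. All three sequences are weakly increasing, so
$$Z_k=Z_{k+1}\ \Longrightarrow\ \kappa_k\le\kappa_{k+1}.\tag{3.3}$$
For the empty partition, all $\kappa_k$ vanish if $i>0$. If $i=0$, the empty partition has $Z_1=0$, and for $j\ge1$ it has $Z_{2j}=Z_{2j+1}$ and $(\kappa_{2j+1},\kappa_{2j})=(1,-1)$. Fix a large odd $K$, and put
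$$\Sigma(k)=-\sum_{k<l\le K}\kappa_l\qquad(0\le k\le K).$$

*Step 1: the added node.* The crystal structure of [TW, §3.3, §3.5] is the tensor product of the crystal structures on the sets $\mu^\pm$. By (2.4) it has the following description. Read the indices $k$ in decreasing order, writing $+$ if $\kappa_k=1$ and $-$ if $\kappa_k=-1$. Cancel pairs $+-$. Then $\tilde f_i$ acts at the index $q$ of the leftmost remaining $+$, and reverses the steps adjacent to $Z_q$.

The indices $k>K$ contribute only cancelling pairs. So $q$ is the least $k$ at which $\Sigma(k)$ is maximal. Adding an $i$-node does not change the heights of columns of other residues. Hence passing from $\mu$ to $\nu$ increases $Z_q$ by $2$ and fixes the other $Z_k$. The added node therefore has level $Z_q$.

*Step 2: computing $\sigma_{it}$.* The sequence $(Z_k)$ lists the height of each $i$-column once. For $i'=i\pm1$, the sequences $(Z'_k)$ and $(Z''_k)$ together list the height of each $i'$-column $-\langle h_i,\alpha_{i'}\rangle$ times.

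Write $u_+=\max(u,0)$. For $s\equiv\bar c\pmod 2$, column $c$ has $\frac12\big((y(c)-s)_+-(\bar c-s)_+\big)$ nodes of level at least $s$. So by (3.2), $\sigma_{it}(x(\mu))$ equals
$$\frac12\sum_{k\le K}\Big((Z_k-t)_++(Z_k-t-2)_+-(Z'_k-t-1)_+-(Z''_k-t-1)_+\Big)$$
minus the same expression for the empty partition. The index $k$ contributes $0$ if $Z_k\le t$, and $-\kappa_k$ if $Z_k>t$. For the empty partition the total is $0$, since $t\ge0$ and $K$ is odd. Thus
$$\sigma_{it}(x(\mu))=\Sigma(k(t)),\qquad\text{where }k(t)=\#\{k\le K:Z_k\le t\}.$$

*Step 3: comparison.* If $t<Z_q$, then $k(t)<q$, so $\sigma_{it}<\Sigma(q)$. Suppose that $q<K$ and $Z_{q+1}=Z_q$. Then (3.3) gives $\kappa_{q+1}=1$, so $\Sigma(q+1)>\Sigma(q)$, a contradiction. Therefore $k(Z_q)=q$. It follows that $t=Z_q$ is the least index maximising $\sigma_{it}$. ∎

## 4. Tableaux with a ladder word

### 4.1. Schedules

Let $\lambda$ be strict. In unshifted coordinates, a standard shifted tableau is a numbering of the nodes that increases along the arrows $(r,c)\to(r,c+1)$ and $(r,c+1)\to(r+1,c)$.

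A *schedule* on $\lambda$ gives each node a *time* $\tau(r,c)\in\mathbb Z_{\ge0}$, with $\tau(r,c)\equiv\bar c\pmod 2$, so that times weakly increase along the arrows. It has *type* $x$ if exactly $x_{it}$ nodes of residue $i$ have time $t$, for all $(i,t)\in J$. A *twin* is a pair of nodes with equal time, one in column $jp$ and one in column $jp+1$, for some $j\ge1$. Let $\operatorname{tw}(\tau)$ be the number of twins.

**Lemma 4.1.**

1. *For any schedule $\tau$, the delay $\tau-L$ is nonnegative and weakly increases down each column.*
2. *The number of standard shifted $\lambda$-tableaux with residue word $\mathbf i(x)$ is $x!\sum_\tau2^{-\operatorname{tw}(\tau)}$, where $\tau$ runs over the schedules on $\lambda$ of type $x$.*

*Proof.* (1) Parity gives $\tau(1,c)\ge\bar c$. If $(r+1,c)\in\lambda$, there is a route of two arrows from $(r,c)$ to $(r+1,c)$ through column $c+1$. If $c>1$, there is another through column $c-1$. At least one of these routes passes through a time of the opposite parity. Hence $\tau(r+1,c)\ge\tau(r,c)+2$, and (1) follows.

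(2) The blocks $i^{x_{it}}$ of the residue word turn a tableau into a schedule of type $x$. To recover a tableau from a schedule, we must order the nodes within each block. The only constraints come from arrows between nodes of equal time. By parity, such an arrow joins a twin.

Conversely, the nodes in columns $jp$ and $jp+1$ form a chain of arrows, so the order within each twin is forced. By (1), distinct twins are disjoint. Hence there are $x!/2^{\operatorname{tw}(\tau)}$ admissible orderings. ∎

We encode a schedule by its *time sets*
$$T_c=\{t<\bar c:\ t\equiv\bar c \bmod 2\}\ \cup\ \{\tau(r,c):1\le r\le\lambda'_c\}.$$
The elements less than $\bar c$ are called *virtual*.

Conversely, suppose we are given sets $T_c\subseteq\bar c+2\mathbb Z$ that contain all virtual elements, and only finitely many other elements in total. They come from a schedule on a strict partition if and only if:

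- **(T1)** for $p\nmid c$, the elements of $T_c$ and $T_{c+1}$ alternate;
- **(T2)** for $p\mid c$ and all $t$, we have $|T_c\cap[\bar c,t]|-|T_{c+1}\cap[\bar c,t]|\in\{0,1\}$.

Indeed, each condition says that $\lambda'_c-\lambda'_{c+1}\in\{0,1\}$ and that
$$\tau(1,c)\le\tau(1,c+1)\le\tau(2,c)\le\tau(2,c+1)\le\cdots.$$
Below, in a set written $\{t<y\}$, the variable $t$ runs over the integers of the same parity as $y$.

### 4.2. Comparison between windows

**Lemma 4.2.** *Let $\mu\in\mathcal S_p$, and let $\tau$ be a schedule of type $x(\mu)$ on a strict partition $\lambda$. Then $\lambda\lesssim\mu$. If $\lambda\sim\mu$, then*
$$T_c=\{t<y_\mu(c)\}\quad\text{if }c\le h\text{ or }c\text{ has residue }h,\tag{4.1}$$
*and in each window $j\ge1$, for all $i\in I$,*
$$T_{jp-i}\cap T_{jp+i+1}=\{t<V(i)\},\qquad T_{jp-i}\cup T_{jp+i+1}=\{t<U(i)\}.\tag{4.2}$$

*Proof.* Clearly $N_{i0}(\lambda)=N_{i0}(\mu)$. Fix $i\in I$ and $j\ge1$, and let $C$ be the set of $i$-columns $c\ge jp-h$. By Lemma 2.1(a) there is $t_0\equiv i\pmod2$ such that $y_\mu\ge t_0$ on $C$ and $y_\mu\le t_0$ on the other $i$-columns.

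Let $X$ be the set of all nodes $(r,c)$ with $r\ge1$, $c\in C$ and level less than $t_0$. The nodes of $\mu$ in $C$ are the nodes of $X$ together with all $i$-nodes of $\mu$ of level at least $t_0$. Thus
$$N_{ij}(\mu)=|X|+\sum_{t\ge t_0}x_{it}(\mu).$$
Since $\tau\ge L$, every node of $\lambda$ in $C$ with time less than $t_0$ belongs to $X$. At most $\sum_{t\ge t_0}x_{it}(\mu)$ nodes of $\lambda$ in $C$ have time at least $t_0$. Hence $N_{ij}(\lambda)\le N_{ij}(\mu)$.

Suppose equality holds. Then all $i$-nodes of $\lambda$ with time at least $t_0$ lie in $C$. Also, every node of $X$ lies in $\lambda$ and has time less than $t_0$. In a column meeting $X$, the last node of $X$ has level $t_0-2$, so its delay is $0$. By Lemma 4.1(1), every node of $X$ has delay $0$. Therefore the multiset of times of $\lambda$ in $C$ equals the multiset of levels of $\mu$ in $C$.

If $\lambda\sim\mu$, this equality of multisets holds for all $j\ge1$. It holds for $j=0$ because $\tau$ has type $x(\mu)$. Subtracting the equalities for consecutive $j$ and adjoining the virtual elements gives (4.1) and (4.2). ∎

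### 4.3. Inside a window

**Proposition 4.3.** *Let $\mu\in\mathcal S_p$, and let $\lambda\sim\mu$ be strict. Then $\lambda$ has a schedule of type $x(\mu)$ if and only if $\lambda\in Q(\mu)$. This schedule is unique and has $\sum_{j\ge1}\mu'_{jp+1}$ twins. Moreover, every colouring gives an element of $Q(\mu)$, and $|Q(\mu)|=2^{f(\mu)}$.*

*Proof.* A family of sets satisfying (4.1) and (4.2) amounts to a choice of signs on the boxes with $\epsilon_j(h,s)=-1$. Namely,
$$\epsilon_j(i,s)=\begin{cases}+1&\text{if }V(i)+2s-2\in T_{jp-i},\\-1&\text{if }V(i)+2s-2\in T_{jp+i+1}.\end{cases}$$
We show that the family comes from a schedule exactly when the signs form a colouring. Condition (T1) is automatic for $c\le h$, so fix a window $j\ge1$.

*Condition (T2).* For $c=jp$, this says that all partial sums of $\epsilon_j(0,1),\epsilon_j(0,2),\dots$ lie in $\{0,1\}$. Equivalently, $\epsilon_j(0,s)=(-1)^{s-1}$.

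*Condition (T1).* Let $1\le i\le h$, and consider the two pairs of columns $\{jp-i,\,jp-i+1\}$ and $\{jp+i,\,jp+i+1\}$. Write $\{i-1,i\}=\{k,k'\}$ with $V(k')=V(k)+1$. Then $g_{k'}$ is $g_k$ or $g_k-1$.

For each of the two pairs, the union of its time sets contains all integers less than $V(k)$. The remaining elements are the consecutive integers $V(k),V(k)+1,\dots$ corresponding to the boxes
$$(k,1),\ (k',1),\ (k,2),\ (k',2),\ \dots.$$
The signs distribute these integers between the two pairs. So (T1) holds for both pairs exactly when, for each sign, the boxes of that sign have first coordinates $k,k',k,\dots$ in this order. By induction on $s$, this is equivalent to $\epsilon_j(k,s)=\epsilon_j(k',s)$ for all $s\le g_{k'}$. Thus (T1) says precisely that the signs are constant on ribbons.

*Virtual elements.* It remains to check that the sets given by a colouring contain all virtual elements. For $T_{jp-i}$ this holds because $V(i)\ge2hj-i$.

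For $T_{jp+i+1}$, note that $U(i')\ge2hj+i'$ for all $i'$. So a virtual element that is at least $V(i)$ has the form $V(i)+2s-2<2hj+i$ for some box $(i,s)$. For every $i'\ge i$ we then have
$$2g_{i'}\ge(2hj+i')-\big(V(i)+i'-i\big)>2s-2.$$
Hence $(i,s)$ lies on an outer ribbon and has sign $-1$, as required. In windows beyond the first row of $\mu$, all ribbons are outer and only virtual elements occur.

So the schedules of type $x(\mu)$ on strict partitions $\lambda\sim\mu$ correspond bijectively to the colourings. The heights of columns $jp-i$ and $jp+i+1$ of $\lambda$ exceed $V(i)$ by twice the number of positive and of negative boxes $(i,s)$, respectively. This gives (1.1).

A free ribbon beginning at $(i,s)$ has $g_{i-1}=s-1$ and $g_i=s$, so its sign is $a_{ij}(\lambda)-a_{i-1,j}(\lambda)$. Hence distinct colourings give distinct partitions. Finally, by (4.2), window $j$ has $\frac12(V(0)-2hj)=\mu'_{jp+1}$ twins. ∎

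**Lemma 4.4.**

1. *$\hat\mu$ is the greatest element of $Q(\mu)$ for $\preceq$.*
2. *$2f(\mu)+\ell_p(\mu)$ is constant on each $\sim$-class of $\mathcal S_p$.*

*Proof.* (1) The box $(i,s)$ lies on an inner ribbon exactly when $s\le\underline g_i$. For fixed $i$, the signs of these boxes sum to $\frac12-\frac12(-1)^{\underline g_i}$. So by (1.1) and (2.5), every $\lambda\in Q(\mu)$ satisfies
$$|a_{ij}(\lambda)-\tfrac12|\le g_i-\underline g_i+\tfrac12=|a_{ij}(\hat\mu)-\tfrac12|.$$
The number $\underline g_i$ is constant along each free ribbon and is $0$ along each outer ribbon. Giving these ribbons the sign $-(-1)^{\underline g_i}$ therefore defines a colouring. By Lemma 2.3, its partition is $\hat\mu$.

(2) Counting the ends of ribbons in window $j$ gives
$$\#\{i\ge1:g_i\ne g_{i-1}\}=2\cdot\#\{\text{free ribbons in window }j\}+g_0+g_h.$$
The left side depends only on the parities of the $a_{ij}(\mu)$. So it is constant on the $\sim$-class, as is $g_h$. Since $g_0$ is the multiplicity of $jp$ in $\mu$, the claim follows by summing over $j$. ∎

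## 5. Proofs of the theorems

Fix $n$. For strict $\lambda$ and $\mu,\nu\in\mathcal S_p$, all of size $n$, put
$$P_{\lambda\mu}=\frac{[S(\lambda)]_{\mathbf i(x(\mu))}}{x(\mu)!},\qquad u_{\nu\mu}=\frac{[D^\nu]_{\mathbf i(x(\mu))}}{x(\mu)!}.$$
By (F2), $u_{\nu\mu}$ is a nonnegative integer. By (3.1) and Proposition 3.1, $u_{\mu\mu}=1$. Hence
$$P_{\lambda\mu}=\sum_\nu d_{\lambda\nu}u_{\nu\mu}\ \ge\ d_{\lambda\mu}.\tag{5.1}$$
Let $\gamma(\mu)$ be the number of $0$-nodes of $\mu$. By (F1) and Lemma 4.1(2),
$$P_{\lambda\mu}=2^{\lceil(n-\ell(\lambda))/2\rceil-\lceil(n-\gamma(\mu))/2\rceil}\sum_\tau2^{-\operatorname{tw}(\tau)},\tag{5.2}$$
where $\tau$ runs over the schedules on $\lambda$ of type $x(\mu)$.

For any $p$-strict partition $\pi$ of $n$, put $e(\pi)=\sum_{j\ge1}\pi'_{jp+1}$. Then $\gamma(\pi)=\ell(\pi)+\ell_p(\pi)+2e(\pi)$, and so
$$2^{\lceil(n-\ell(\pi))/2\rceil-\lceil(n-\gamma(\pi))/2\rceil-e(\pi)}=\delta(\pi).\tag{5.3}$$
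Also $\ell=N_{00}-N_{01}$, so $\ell$ is constant on $\sim$-classes. Lemma 4.2 and Proposition 4.3 now give
$$P_{\lambda\mu}=\begin{cases}0&\text{if }\lambda\not\lesssim\mu,\\0&\text{if }\lambda\sim\mu\text{ and }\lambda\notin Q(\mu),\\ \delta(\mu)&\text{if }\lambda\in Q(\mu).\end{cases}\tag{5.4}$$

### Proof of Theorem A

By (5.4) and Lemma 4.4(1), $P_{\lambda\mu}\neq0$ implies $\lambda\preceq\hat\mu$, and $P_{\hat\mu\mu}=\delta(\mu)$. With (5.1), this proves the vanishing statement.

Order the elements $\mu\in\mathcal S_p$ of size $n$ by a total order refining the order $\preceq$ on the $\hat\mu$. By (5.1), the square matrices
$$\mathbf P=(P_{\hat\nu\mu}),\qquad \mathbf D=(d_{\hat\nu\mu}),\qquad \mathbf U=(u_{\nu\mu})$$
satisfy $\mathbf P=\mathbf D\mathbf U$. Both $\mathbf P$ and $\mathbf D$ are triangular, and $\mathbf P$ is invertible over $\mathbb Q$. So $\mathbf D$ is invertible, and $\mathbf U=\mathbf D^{-1}\mathbf P$ is triangular. Since $u_{\mu\mu}=1$, we conclude that $d_{\hat\mu\mu}=P_{\hat\mu\mu}=\delta(\mu)$. ∎

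### Proof of Theorem B

The size of $Q(\mu)$ was found in Proposition 4.3. By (5.4), it remains to prove that $d_{\lambda\mu}=P_{\lambda\mu}$ for strict $\lambda\sim\mu$. We use induction on $\hat\mu$ with respect to $\preceq$.

Suppose the equality fails. By (5.1), $d_{\lambda\nu}u_{\nu\mu}\ne0$ for some $\nu\ne\mu$. Then $P_{\hat\nu\mu}\ge d_{\hat\nu\nu}u_{\nu\mu}>0$, so $\hat\nu\prec\hat\mu$. Thus $\lambda\lesssim\nu\lesssim\mu$, which forces $\nu\sim\mu$.

By induction and (5.1), $P_{\pi\mu}\ge d_{\pi\nu}=\delta(\nu)$ for every $\pi\in Q(\nu)$. So (5.4) gives
$$Q(\nu)\subseteq Q(\mu)\qquad\text{and}\qquad\delta(\nu)\le\delta(\mu).$$
The inclusion is proper, because $\hat\mu\notin Q(\nu)$. Hence $f(\nu)<f(\mu)$. Lemma 4.4(2) then gives $\ell_p(\nu)\ge\ell_p(\mu)+2$. Since $\ell(\nu)=\ell(\mu)$, it follows that $\delta(\nu)\ge2\delta(\mu)$, a contradiction. ∎

### Proof of Theorem C

Proposition 2.2 gives $\lambda^R$. If $d_{\lambda\nu}\ne0$, then by (5.1) and (5.2) $\lambda$ has a schedule $\tau$ of type $x(\nu)$. Since $\tau\ge L$,
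$$\sum_{s\ge t}x_{is}(\lambda)\le\sum_{s\ge t}x_{is}(\nu)\quad\text{for all }i,t,\tag{5.5}$$
with equality for $t=0$. This is the last assertion of the theorem.

Now take $\mu=\lambda^R$. In a schedule on $\lambda$ of type $x(\mu)$, the times have the same sum as the levels. So $\tau=L$ is the only such schedule. It has $e(\lambda)$ twins, and (5.2) and (5.3) give $P_{\lambda\mu}=\delta(\lambda)$.

Suppose $d_{\lambda\nu}u_{\nu\mu}\neq0$. By (5.5), $\sum_{s\le t}x_{is}(\mu)\ge\sum_{s\le t}x_{is}(\nu)$ for all $i,t$. So $x(\mu)\ge x(\nu)$ lexicographically. On the other hand, $\mathbf i(x(\mu))$ is a weight of $D^\nu$, so $x(\mu)\le\xi(D^\nu)=x(\nu)$ lexicographically. Hence $x(\nu)=x(\mu)$, and $\nu=\mu$ by Proposition 2.2. Now (5.1) gives $d_{\lambda\mu}=P_{\lambda\mu}=\delta(\lambda)$. ∎

### Proof of Corollary D

(1) If $d_{\lambda\mu}\ne0$, then $N_{00}(\lambda)=N_{00}(\mu)$ and $N_{01}(\lambda)\le N_{01}(\mu)$. So $\ell(\lambda)\ge\ell(\mu)$. Conversely, $D^\mu$ occurs in $S(\hat\mu)$, and $\ell(\hat\mu)=\ell(\mu)$.

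(2) We use the standard passage from supermodules to modules [Kl, Chapter 22]. The supermodule $S(\lambda)$ has type M if $n-\ell(\lambda)$ is even, and $D^\mu$ has type M if $n-\gamma$ is even. Otherwise they have type Q.

- An irreducible of type M is irreducible for the double cover of $\mathfrak S_n$. It splits into two conjugate irreducibles for the double cover of $\mathfrak A_n$.
- An irreducible of type Q is the sum of two associate irreducibles for the first group. It is twice an irreducible for the second.

So the irreducible modular representations of $G$ with the given content correspond bijectively to the $D^\mu$ with that content, and all $G$-constituents of $S(\lambda)$ have the same reduction. Their row of decomposition numbers is $(d_{\lambda\mu})_\mu$, halved if $S(\lambda)$ has type Q and the $D^\mu$ have type M.

For $\lambda=\hat\mu$, halving occurs exactly when $n-\ell(\mu)$ and $\ell_p(\mu)$ are both odd, because $\gamma\equiv\ell(\mu)+\ell_p(\mu)\pmod2$. This is also exactly when $\delta(\mu)=2\cdot2^{\lfloor\ell_p(\mu)/2\rfloor}$. The claim now follows from Theorem A. ∎

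## References

[ABO] G. E. Andrews, C. Bessenrodt, J. B. Olsson, *Partition identities and labels for some modular characters*, Trans. Amer. Math. Soc. 344 (1994), 597–615.

[Be] C. Bessenrodt, *Representations of the covering groups of the symmetric groups and their combinatorics*, Sém. Lothar. Combin. 33 (1994).

[BG] O. Brunat, J.-B. Gramain, *Basic sets for the double covering groups of the symmetric and alternating groups in odd characteristic*, arXiv:1606.02631.

[BK1] J. Brundan, A. Kleshchev, *Hecke–Clifford superalgebras, crystals of type $A^{(2)}_{2\ell}$ and modular branching rules for $\widehat S_n$*, Represent. Theory 5 (2001), 317–403.

[BK2] J. Brundan, A. Kleshchev, *James' regularization theorem for double covers of symmetric groups*, J. Algebra 306 (2006), 128–137.

[BMO] C. Bessenrodt, A. O. Morris, J. B. Olsson, *Decomposition matrices for spin characters of symmetric groups at characteristic 3*, J. Algebra 164 (1994), 146–172.

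[Fa] M. Fayers, *Crystals, regularisation and the Mullineux map*, arXiv:2105.06302.

[FKM] M. Fayers, A. Kleshchev, L. Morotti, *Decomposition numbers for abelian defect RoCK blocks of double covers of symmetric groups*, arXiv:2303.03304.

[FMP] H. K. Farahat, W. Müller, M. H. Peel, *The modular characters of the symmetric groups*, J. Algebra 40 (1976), 354–363.

[Ja] G. D. James, *On the decomposition matrices of the symmetric groups II*, J. Algebra 43 (1976), 45–54.

[Kl] A. Kleshchev, *Linear and Projective Representations of Symmetric Groups*, Cambridge University Press, 2005.

[LT] B. Leclerc, J.-Y. Thibon, *$q$-deformed Fock spaces and modular representations of spin symmetric groups*, J. Phys. A 30 (1997), 6163–6176.

[Mo] L. Morotti, *Composition factors of 2-parts spin representations of symmetric groups*, Algebr. Comb. 3 (2020), 1283–1291.

[Mü] J. Müller, *Brauer trees for the Schur cover of the symmetric group*, J. Algebra 266 (2003), 427–445.

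[Na] M. Nazarov, *Young's orthogonal form of projective representations of the symmetric group*, J. London Math. Soc. 42 (1990), 437–451.

[NZ] T. Nakashima, A. Zelevinsky, *Polyhedral realizations of crystal bases for quantized Kac–Moody algebras*, Adv. Math. 131 (1997), 253–278.

[Ti] P. Tingley, *Monomial crystals and partition crystals*, SIGMA 6 (2010), 035.

[TW] S. Tsuchioka, M. Watanabe, *Schur partition theorems via perfect crystal*, arXiv preprint (2016), version of February 2024.
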